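\documentclass{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\def\pa{\partial}
\def\ls{\lesssim}
\def\N{\mathcal N}
\def\DD{\mathcal D}
\def\AA{\mathcal A}
\def\JJ{\mathcal J}
\def\VV{\mathcal V}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\begin{document}

\title{The full range of the $r^p$ method for the wave equation,
with applications to black hole spacetimes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We extend the $r^p$-weighted energy hierarchy of Dafermos and Rodnianski beyond $p=2$ without using additional derivatives of the solution or of the metric. Suppose that a metric in Bondi form approaches the Minkowski metric like $r^{-\kappa}$, together with one tangential derivative. Its time dependence may be arbitrary. We show that energy boundedness and integrated local energy decay imply $\tau^{-p}$ decay of the energy flux for all $1\le p\le 3+2\kappa$, in terms of the initial energy and the initial $r^p$-weighted flux alone. Both ends of this range are sharp. On all subextremal Kerr exteriors we obtain the estimate for $1\le p\le5$ with a logarithmic loss of regularity, which is optimal already on Schwarzschild.
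\end{abstract}

\section{Introduction}

Consider the wave equation
\begin{equation}\label{wave}
\Box_g\phi=0
\end{equation}
on an asymptotically flat spacetime of dimension $3+1$, foliated by hypersurfaces $\Sigma_\tau$ which are outgoing null cones for $r\ge R$. The energy flux $E(\tau)$ through $\Sigma_\tau$ measures the part of the wave which has not yet been radiated away. We ask how fast it decays, and how little one needs to know about $\phi$ and $g$ to prove this.

The classical methods of Morawetz~\cite{Mor} and Klainerman~\cite{Kl} rely on vector fields which grow in time. Dafermos and Rodnianski~\cite{DR} replaced these by three ingredients:
\begin{enumerate}[(i)]
\item integrated local energy decay,
\item a hierarchy of identities for $\psi=r\phi$ near null infinity, with weights $r^p$,
\item boundedness of the energy.
\end{enumerate}
In the absence of trapping, their conclusion is the case $p=2$ of
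\begin{equation}\label{main}
E(\tau)\le C(1+\tau)^{-p}\,\DD_p,\qquad
\DD_p:=E(0)+\int_{\Sigma_0\cap\{r\ge R\}}r^p(\pa_r\psi)^2\,dr\,d\omega .
\end{equation}
Here $\pa_r$ is tangent to the generators of the cone. On black hole exteriors their estimate requires two more derivatives. The hierarchy stops at $p=2$ because its angular term carries the factor $2-p$.

The method was extended to time-dependent metrics by Yang~\cite{Yang} and, in great generality, by Moschidis~\cite{Mos}. Faster rates have been obtained by commuting the equation. Schlue~\cite{Sch} and Moschidis improved the decay of higher-order energies. Angelopoulos, Aretakis and Gajic~\cite{AAG} proved $\tau^{-5+\epsilon}$ decay of $E$ on stationary, spherically symmetric backgrounds, in terms of a weighted fifth-order norm. They extend the range of $p$ directly for the spherical mean, and commute twice with $r^2\pa_r$ for the remainder. Sharp pointwise decay, that is, Price's law and its generalisations, is established in~\cite{Tat,MTT,Hin,AAGK,Looi,LO}. These results require many weighted derivatives of the data and of the metric. They also assume that the metric is stationary, or that it is controlled under differentiation by a scaling vector field.

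We show here that the first-order estimate \eqref{main} itself remains true up to and including the rate of Price's law. The hypotheses are defined precisely in Section~\ref{notation}.

\begin{theorem}\label{thm1}
Let $g$ satisfy the asymptotic flatness condition \eqref{AF} with some $\kappa>0$, and let $\phi$ be a solution of \eqref{wave} satisfying \eqref{EB} and \eqref{ILED}. Then \eqref{main} holds for all
\[
1\le p\le 3+2\kappa .
\]
The constant depends only on $p$, $\kappa$, $R$ and the constants in these three hypotheses.
\end{theorem}

Condition \eqref{AF} involves one derivative of $g$ along the cones. It involves no time derivative and says nothing about $r\le R$. Spacetimes with non-zero mass have $\kappa=1$, so that $p\le5$. If $g$ is flat for large $r$, every $p\ge1$ is allowed. We shall see that \eqref{main} fails for $p<1$ even on Minkowski space, and that for each $\kappa$ the exponent $3+2\kappa$ cannot be increased.

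The proof uses much less than (i). For this reason it also applies in the presence of trapping. Let $T$ be the vector field generating the foliation, and let $\phi_\sigma$ be the translate of $\phi$ by time $\sigma$ along $T$.

\begin{theorem}\label{thm2}
On a Kerr exterior with $|a|<M$, solutions of \eqref{wave} satisfy, for $1\le p\le5$,
\begin{equation}\label{mainK}
E(\tau)\le C(1+\tau)^{-p}\Big(\DD_p+\sup_{0<\sigma<1/2}|\log\sigma|^p\,E[\phi_\sigma-\phi](0)\Big).
\end{equation}
The last term is at most $C\,E[\phi](0)\log^p\big(2+E[T\phi](0)/E[\phi](0)\big)$.
\end{theorem}

The additional term has no weight in $r$, and costs less than any positive fraction of a derivative.

The new idea is a change of unknown. We follow each differentiation along the generators of the cone by an integration along them against the Poisson kernel of the unit ball. After $k$ steps this gives an operator of order zero. The new unknown satisfies the identity of~\cite{DR} with $2-p$ replaced by $2k+2-p$. Since the operator has order zero, perturbations of the metric can be handled by Calder\'on's commutator estimate.

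We derive the new hierarchy on Minkowski space in Section~\ref{mink}, and prove Theorem~\ref{thm1} in Section~\ref{general}. Estimates for $\phi$ itself follow in Section~\ref{pw}. Section~\ref{kerr} treats trapping and proves Theorem~\ref{thm2}. Section~\ref{sharp} shows that the results are sharp.

\section{Notation}\label{notation}

The spacetime is $[0,\infty)_\tau\times\Sigma$, where $\Sigma$ is the union of a compact manifold with boundary, denoted $\{r\le R\}$, and an end $[R,\infty)_r\times S^2$, with $R\ge1$. We set $\Sigma_\tau=\{\tau\}\times\Sigma$ and $T=\pa_\tau$. For $r\ge R$ we also write $u=\tau$, and assume that $g$ has the Bondi form
\[
g=-e^{2\beta}(V\,du^2+2\,du\,dr)+r^2\gamma_{AB}(d\theta^A-U^Adu)(d\theta^B-U^Bdu),
\]
with $\det\gamma=\det\mathring\gamma$. Here $\mathring\gamma$ is the round metric, with area form $d\omega$ and Laplacian $\mathring\Delta$.

Let $s=\log r$ and $D=\pa_s=r\pa_r$. Let $X_0=D$, and let $X_1,X_2,X_3$ be the standard rotation fields. Define a symmetric tensor $h$ on the cylinder $\mathbb R_s\times S^2$ by
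\[
h^{ss}=V-1,\qquad h^{sA}=-rU^A,\qquad h^{AB}=e^{2\beta}\gamma^{AB}-\mathring\gamma^{AB}.
\]
With norms and derivatives taken in the metric $ds^2+\mathring\gamma$, we assume, uniformly in $u$,
\begin{equation}\label{AF}\tag{AF}
|h|+|\nabla h|\le Cr^{-\kappa}.
\end{equation}
The metric and the solutions are taken to be smooth, but no further bounds are used.

We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and inner product of $L^2(S^2)$ at fixed $(u,r)$, and
\[
\|f\|_1^2=\|f\|^2+\sum_{a=0}^3\|X_af\|^2 .
\]
Let $|\pa\phi|$ be the size of the spacetime gradient in a fixed $T$-invariant Riemannian metric. For $R'\ge R$, the local energy and the energy flux are
\[
I_{R'}[\phi](\tau)=\int_{\Sigma_\tau\cap\{r\le R'\}}\big(|\pa\phi|^2+\phi^2\big),\qquad
E[\phi](\tau)=I_R[\phi](\tau)+\int_R^\infty\|\phi\|_1^2\,dr .
\]
If the leaves are uniformly spacelike in $r\le R$, Hardy's inequality shows that $E$ is comparable to the non-degenerate flux of~\cite{DR}. Ingredients (iii) and (i) read
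\begin{align}
E(\tau_2)&\le C\,E(\tau_1)&&(0\le\tau_1\le\tau_2),\label{EB}\tag{EB}\\
\int_\tau^\infty I_{R'}(u)\,du&\le C_{R'}E(\tau)&&(\tau\ge0,\ R'\ge R).\label{ILED}\tag{ILED}
\end{align}

Finally, let $\N$ act on spherical harmonics of degree $\ell$ as multiplication by $\ell$. Thus $-\mathring\Delta=\N(\N+1)$, and $\N$ is the Dirichlet-to-Neumann map of the unit ball. It is a classical pseudodifferential operator of order one. Calder\'on's commutator estimate (\cite{Cal}; see~\cite[\S3.6]{Tay}) gives
\begin{equation}\label{cal}
\|\N(bf)-b\,\N f\|\le C\|b\|_{C^1(S^2)}\|f\| .
\end{equation}

\section{The Minkowski case}\label{mink}

On Minkowski space, $\psi=r\phi$ satisfies
\[
2r\,\pa_uD\psi=\big(D(D-1)+\mathring\Delta\big)\psi=(D+\N)(D-\N-1)\psi .
\]
Let $R_1\ge R$, let $\chi$ be a smooth cutoff equal to $0$ on $(0,1]$ and to $1$ on $[2,\infty)$, and put $\Psi_0=\chi(r/R_1)\psi$. Then
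\begin{equation}\label{eq0}
2r\,\pa_uD\Psi_0=(D+\N)(D-\N-1)\Psi_0+G,
\end{equation}
with $G$ supported in $R_1\le r\le2R_1$. The computations of this section are valid for any $G$, and will be used again for general metrics.

On smooth functions vanishing for $r\le R_1$, the operator $D+\N+j$ has the inverse
\[
(D+\N+j)^{-1}f(s)=\int_0^\infty e^{-s'(\N+j)}f(s-s')\,ds' .
\]
This inverse commutes with $\pa_u$, $\N$ and the $X_a$. It is \emph{causal}, in the sense that its value at $s$ depends only on $f|_{(-\infty,s]}$. For $k\ge0$ define
\[
A_k=\prod_{j=0}^{k-1}\frac{D+j}{D+\N+j+1},\qquad
\tilde A_k=\prod_{j=0}^{k-1}\frac{D+j}{D+\N+j},
\]
and introduce the new unknowns
\[
\Psi_k=A_k\Psi_0,\qquad W_k=(D+k)\Psi_k .
\]
The numerator of $A_k$ is $r^{-k}(r^2\pa_r)^k$, the commutator of~\cite{AAG} up to the weight. Note that
\begin{equation}\label{descent}
W_{k-1}=(D+\N+k)\Psi_k,\qquad\text{so that}\qquad \|W_{k-1}\|\ls\|\Psi_k\|_1 .
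\end{equation}

Since $D\circ r=r(D+1)$, we have
\begin{equation}\label{WA}
\tilde A_k(rD\Psi_0)=rW_k .
\end{equation}
Moreover $\tilde A_k(D+\N)=(D+\N+k)A_k$, and
\[
(D+\N+k)(D-\N-1)=(D-1)(D+k)-\N(\N+k+1).
\]
Applying $\tilde A_k$ to \eqref{eq0}, we therefore find
\begin{equation}\label{eqk}
2r\,\pa_uW_k=(D-1)W_k-\N(\N+k+1)\Psi_k+\tilde A_kG .
\end{equation}

Let $w(u,r)>0$ be a smooth weight, and set
\[
q=\frac{Dw}{w},\qquad \varpi=r^{-2}w,\qquad \|f\|_*^2=\langle f,\N(\N+k+1)f\rangle\simeq\sum_{a=1}^3\|X_af\|^2 .
\]
To avoid assumptions at infinity, we integrate over $r\le\rho-u$, where $\rho$ is large. We write $|_\rho$ for evaluation at $r=\rho-u$. Let $Q=\int r\varpi\|W_k\|^2ds$. Pairing \eqref{eqk} with $\varpi W_k$ and integrating by parts in $s$ gives
\begin{multline}\label{WE}\tag{$k$-WE}
\frac{dQ}{du}+\frac12\int\varpi\Big(q\|W_k\|^2+(2k+2-q)\|\Psi_k\|_*^2\Big)ds
+\frac12\varpi\big(\|W_k\|^2+\|\Psi_k\|_*^2\big)\Big|_\rho\\
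=\int r^{-1}\pa_uw\,\|W_k\|^2ds+\int\varpi\langle W_k,\tilde A_kG\rangle\,ds .
\end{multline}
In the same way we obtain the Hardy identity
\begin{equation}\label{hardy}
\int\varpi(2k+2-q)\|\Psi_k\|^2ds+\varpi\|\Psi_k\|^2\Big|_\rho=2\int\varpi\langle\Psi_k,W_k\rangle\,ds .
\end{equation}

For $k=0$ and $w=r^p$, \eqref{WE} is the identity of~\cite{DR}. For general $k$, its bulk term controls $\int r^{p-2}\|\Psi_k\|_1^2\,ds$ whenever $0<p<2k+2$. By \eqref{descent}, the bulk term at level $(k,p)$ thus controls the flux at level $(k-1,p-1)$. This is the extended hierarchy.

It remains to see that the change of unknown costs no regularity. Fix $k\ge1$ and $\alpha\in[0,k)$. Call a weight $\mu(r)\ge0$ \emph{admissible} if $r^{-2\alpha}\mu$ is non-increasing. Call an operator $S$ \emph{bounded} if
\[
\int\mu\|Sf\|^2ds\le C_{k,\alpha}\int\mu\|f\|^2ds
\]
for all admissible $\mu$ and all smooth $f$ vanishing for $r\le R_1$. Put
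\[
J=D+\N+k,\qquad Z=DJ^{-1}.
\]

\begin{lemma}\label{mult}
The operators $J^{-1}$, $X_aJ^{-1}$, $A_k$, $\tilde A_k$, $J(A_k-Z^k)$ and $J(\tilde A_k-Z^k)$ are bounded.
\end{lemma}

\begin{proof}
It suffices to take $\mu=r^{2\alpha}$. Indeed, causality then gives the estimate for $\mu=r^{2\alpha}1_{s\le s_0}$, and every admissible weight is a superposition of such weights.

On harmonics of degree $\ell$ the rotations have norm at most $\ell$, and the other operators are rational functions of $D$. Take the Laplace transform in $s$, so that $D$ becomes $\zeta$. By Plancherel's theorem, we must check that these functions have no poles in $\operatorname{Re}\zeta\ge-\alpha$, and are bounded on the line $\zeta=-\alpha+i\xi$ uniformly in $\ell$.

On this line $|\zeta+\ell+k|\simeq1+|\xi|+\ell$. This settles $J^{-1}$ and $X_aJ^{-1}$, hence also $Z$. If $\ell\ge k$, all denominators in $A_k$ and $\tilde A_k$ are of this same size and vanish only in $\operatorname{Re}\zeta\le-k$. Each factor then differs from $\zeta/(\zeta+\ell+k)$ by $O((1+|\xi|+\ell)^{-1})$, as required. If $\ell<k$, every denominator $\zeta+j$ with $j<k$ is cancelled by a numerator. What is left is a finite collection of rational functions, with poles in $\operatorname{Re}\zeta\le-k$, which are $1+O(|\zeta|^{-1})$ at infinity.
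\end{proof}

\section{The asymptotically flat case}\label{general}

Let $\operatorname{Div}$ be the divergence on the cylinder, and let $\mathbf 1$ be its inverse metric. Since $\sqrt{|g|}=e^{2\beta}r^2\sqrt{\det\mathring\gamma}$, we have
\[
e^{2\beta}r^2\Box_g\phi=-2\pa_uD\psi+r^{-1}\operatorname{Div}\big((\mathbf 1+h)(d\psi-\psi\,ds)\big).
\]
The $X_a$ are divergence free and $\mathbf 1=\sum X_a\otimes X_a$. Hence
\[
Hf:=\operatorname{Div}(h\,df)=X_a(h^{ab}X_bf),
\]
where $h^{ab}=h^{ba}$ and $X_ch^{ab}$ are functions of size $O(r^{-\kappa})$. Thus \eqref{eq0} holds with $G=H\Psi_0+F_0$, where
\begin{equation}\label{F0}
\|F_0\|\ls r^{-\kappa}\|\Psi_0\|_1+\|F^{\rm cut}\|,\qquad \int\|F^{\rm cut}\|^2ds\le C_{R_1}I .
\end{equation}
Here $F^{\rm cut}$ is supported in $R_1\le r\le2R_1$, and $I=I_{2R_1}(u)$. In this section, implicit constants never depend on $\tau$ or $\rho$. Until $R_1$ is fixed, only the constants multiplying $I$ or $\DD_p$ may depend on it.

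We write the source in \eqref{eqk} as
\[
\tilde A_kG=H\Psi_k+F_k,\qquad F_k=\tilde A_kF_0+(\tilde A_kH-HA_k)\Psi_0 .
\]

\begin{lemma}\label{comm}
For $k\ge1$ and admissible $\mu$,
\[
\int\mu\|F_k\|^2ds\ls\int\mu\,r^{-2\kappa}\|\Psi_0\|_1^2\,ds+\int\mu\|F^{\rm cut}\|^2ds .
\]
\end{lemma}

\begin{proof}
The weight $\mu r^{-2\kappa}$ is also admissible. The term $\tilde A_kF_0$ is handled by Lemma~\ref{mult} and \eqref{F0}. Next,
\[
\tilde A_kH-HA_k=(\tilde A_k-Z^k)H+H(Z^k-A_k)+\sum_{i=0}^{k-1}Z^i[Z,H]Z^{k-1-i}.
\]
By Lemma~\ref{mult}, $X_a(\tilde A_k-Z^k)$ and $X_a(A_k-Z^k)$ are bounded. This takes care of one derivative in each of the first two terms. The other derivative can be placed on $\Psi_0$, so these terms obey the estimate. For the sum, the relation $JZ=D$ gives $J[Z,H]=[D,H]-[J,H]Z$. Explicitly,
\[
[Z,H]f=X_aJ^{-1}\Big((Dh^{ab})X_bf-\big((Dh^{ab})+[\N,h^{ab}]\big)ZX_bf\Big).
\]
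Now apply \eqref{cal} on each sphere, together with \eqref{AF} and Lemma~\ref{mult}.
\end{proof}

The principal part $H\Psi_k$ is treated by integration by parts. Since $2h^{ab}X_aD\Psi_k\,X_b\Psi_k=h^{ab}D(X_a\Psi_kX_b\Psi_k)$, we have, for bounded $q$,
\begin{equation}\label{Hterm}
\Big|\int\varpi\langle W_k,H\Psi_k\rangle\,ds\Big|\ls\int\varpi r^{-\kappa}\|\Psi_k\|_1^2\,ds+\varpi r^{-\kappa}\|\Psi_k\|_1^2\Big|_\rho .
\end{equation}
Suppose that $\frac12\le q\le2k+2-\delta$ for some $\delta>0$. By \eqref{hardy}, the bulk and boundary terms on the left of \eqref{WE} control both $\int\varpi\|\Psi_k\|_1^2ds$ and $\varpi\|\Psi_k\|_1^2|_\rho$. As $\Psi_k$ vanishes for $r\le R_1$, we can absorb \eqref{Hterm} by taking $R_1$ large. This gives
\begin{equation}\label{WEg}\tag{$k$-WE-AF}
\frac{dQ}{du}+c\int\varpi\|\Psi_k\|_1^2\,ds\le\int r^{-1}\pa_uw\,\|W_k\|^2ds+\int\varpi\|W_k\|\,\|F_k\|\,ds .
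\end{equation}

\subsection*{Summing the hierarchy}

Instead of using the pigeonhole principle at each level, we add the inequalities \eqref{WEg} with suitable coefficients. Let $1\le p\le3+2\kappa$. We call $p=3+2\kappa$ the \emph{endpoint}. Fix $\delta>0$ with
\[
\delta\le\min(\tfrac14,\tfrac\kappa3),\qquad p+2\delta\le\lfloor p\rfloor+1,
\]
and also $p+3\delta<3+2\kappa$ unless $p$ is the endpoint. Define a top level $K$ and exponents $q_k$, $0\le k<K$, by
\[
\begin{array}{lll}
K=0&&\text{if }1\le p<2,\\
K=1,&q_0=p-1&\text{if }2\le p<3,\\
K=\lfloor p\rfloor-2,\quad&q_k=k+2-\delta\quad&\text{if }p\ge3.
\end{array}
\]
Below the endpoint, let $P\in\{p,p+\delta\}$ and $\nu=P-p$. At the endpoint, let $P=p+\delta$ and $\nu=2\delta$. Put $q_K=P$. Given $\tau\ge1$ and a small $\varepsilon>0$, we set $t=1+\varepsilon u$ for $0\le u\le\tau$, and
\begin{align*}
w_k&=r\,t^{P-1}(1+r/t)^{q_k-1}\qquad(k<K),\\
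w_K&=r\,t^{P-1}(1+r/t)^{P-1}(1+r/\tau)^{-\nu}.
\end{align*}
Let $\varpi_k=r^{-2}w_k$, and let
\[
Q_k=\int r\varpi_k\|W_k\|^2ds,\qquad B=\sum_{k=0}^K\int\varpi_k\|\Psi_k\|_1^2\,ds .
\]
The next estimate uses neither \eqref{EB} nor \eqref{ILED}.

\begin{proposition}\label{far}
Let $\varepsilon$ be sufficiently small, and then $R_1$ sufficiently large. If $p<3+2\kappa$, then, with $\rho=\infty$,
\begin{equation}\label{farest}
\sup_{0\le u\le\tau}Q_0+\int_0^\tau B\,du\ls\tau^{P-p}\DD_p+\int_0^\tau t^{P-1}I\,du .
\end{equation}
At the endpoint the same holds with $\tau^\delta\int_0^\tau t^{2+2\delta}I\,du$ added to the right hand side.
\end{proposition}

\begin{proof}
We work with finite $\rho$, and conclude by monotone convergence. Using $t\le2\tau$, one reads off from the definitions that
\begin{gather}
\tfrac12\le Dw_k/w_k\le2k+2-\delta,\qquad w_k|_{u=0}\ls\tau^{P-p}r^p,\notag\\
w_0\gtrsim r\,t^{P-1},\qquad w_{k+1}\gtrsim(1+r/t)\,w_k .\label{wprop}
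\end{gather}
For the last inequality note that $P-\nu-q_{K-1}\ge1$. Furthermore,
\[
\pa_uw_k\le\varepsilon P\,w_k/t\ls\varepsilon\,w_{k+1}/r\quad(k<K),\qquad \pa_uw_K\le\varepsilon P\,w_K/r .
\]
By \eqref{descent}, the first term on the right of \eqref{WEg} is thus $O(\varepsilon B)$ at every level. We sum over $k$, and fix $\varepsilon$ so that these terms are absorbed.

Let $\mathcal Q=(1+t^{-\delta})\sum_kQ_k$. Differentiating the first factor produces the additional good terms $\varepsilon\delta\int rt^{-1-\delta}\varpi_k\|W_k\|^2ds$. By Cauchy--Schwarz,
\[
\frac{d\mathcal Q}{du}+cB\ls\sum_k\int\mu_k\|F_k\|^2ds,\qquad \mu_k=\frac{\varpi_k\,1_{r\le\rho-u}}{1+rt^{-1-\delta}} .
\]
For $k\ge1$, the weight $\mu_k$ is admissible with $\alpha=k-\delta/2$. Lemma~\ref{comm}, and \eqref{F0} for $k=0$, yield
\begin{equation}\label{lyap}
\frac{d\mathcal Q}{du}+cB\ls\sum_k\int\mu_kr^{-2\kappa}\|\Psi_0\|_1^2\,ds+t^{P-1}I .
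\end{equation}
We have $\mu_0\le\varpi_0$. For $k\ge1$, the inequality $1+r/t\ls r^\delta(1+rt^{-1-\delta})$ and $q_k-q_0\ge1$ give
\[
\mu_kr^{-2\kappa}\ls r^{\,q_k-q_0-1+\delta-2\kappa}\,\varpi_0 .
\]
By the choice of $\delta$ the exponent is negative, except for $k=K$ at the endpoint. Apart from that one term, the sum in \eqref{lyap} is therefore absorbed by $B$ for $R_1$ large. Finally, the weights $r^{-3}w_k$ are admissible, so \eqref{WA} and Lemma~\ref{mult} give
\[
Q_k(0)\ls\int r^{-1}w_k\|D\Psi_0\|^2ds\,\Big|_{u=0}\ls\tau^{P-p}\DD_p .
\]
Integrating \eqref{lyap} proves \eqref{farest} below the endpoint.

At the endpoint, the part $r\le t$ of the remaining term is still absorbed, since $\mu_K\ls\varpi_0$ there. For $r\ge t$,
\[
\mu_Kr^{-2\kappa}\ls\tau^\delta t^{1+\delta}\vartheta,\qquad \vartheta:=(r/\tau)^\delta(1+r/\tau)^{-2\delta}.
\]
It therefore suffices to prove
\begin{equation}\label{endp}
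\int_0^\tau t^{1+\delta}\int\vartheta\|\Psi_0\|_1^2\,ds\,du\ls\DD_p+\int_0^\tau t^{2+2\delta}I\,du .
\end{equation}
We may apply \eqref{farest} with the same $\delta$ and with both $p$ and $P$ replaced by $3+2\delta$. In view of \eqref{descent}, it shows that the right hand side of \eqref{endp} controls $\int_0^\tau Y\,du$, where
\[
Y=\int\Big(t^{1+\delta}r^{-\delta}\|\Psi_0\|_1^2+\big(t^{1+\delta}r^\delta+t^\delta r\big)\|D\Psi_0\|^2\Big)ds .
\]
Integrating $D\|\Psi_0\|^2$ shows that $t^{1+\delta}\sup_s\|\Psi_0\|^2\le Y$.

Now let $\Theta(s)=\int_s^\infty\vartheta\,ds'$. Then $\vartheta\le\delta\Theta\ls1$, uniformly in $\tau$. Use \eqref{WE} with $k=0$ and $w=r^2t^{1+\delta}\Theta$. For this weight $2-\delta\le q\le2$ and $(2-q)\varpi=t^{1+\delta}\vartheta$. We estimate the source by \eqref{F0} and \eqref{Hterm}. The derivatives in the boundary term of \eqref{Hterm} are absorbed by the boundary term of \eqref{WE}. Its undifferentiated part, as well as $t^{1+\delta}\int\vartheta\|\Psi_0\|^2ds$, is $O(t^{1+\delta}\sup_s\|\Psi_0\|^2)$. Since $\delta\le\kappa$, we arrive at
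\[
\frac{dQ}{du}+c\,t^{1+\delta}\int\vartheta\|\Psi_0\|_1^2\,ds\ls Y+t^{1+\delta}I .
\]
As $Q(0)\ls\DD_2\le\DD_p$, this proves \eqref{endp}.
\end{proof}

\subsection*{Decay of the energy}

All that is needed from the interior is that, on average, it holds a small fraction of the energy.

\begin{theorem}\label{thm3}
Assume \eqref{AF} and \eqref{EB}, and let $1\le p\le3+2\kappa$. There exist $R'$ and $\eta>0$, depending only on $p,\kappa,R$ and the constants in these two hypotheses, with the following property. If for some $\AA\ge0$ and all $\tau\ge0$
\begin{equation}\label{LED}\tag{LED}
\frac1{1+\tau}\int_\tau^{2\tau+1}I_{R'}\,du\le\eta E(\tau)+\AA(1+\tau)^{-p},
\end{equation}
then $E(\tau)\ls(1+\tau)^{-p}(\DD_p+\AA)$.
\end{theorem}

\begin{proof}
Suppose first that $p<3+2\kappa$. Take $P=p+\delta$ and $R'=2R_1$. By \eqref{wprop}, $t^{P-1}E\ls B+t^{P-1}I$. Let $\tau_n=2^n-1$ and $S_N=\sum_{n=0}^N2^{nP}E(\tau_n)$. Using in turn \eqref{EB}, \eqref{farest} with $\tau=\tau_N$, and \eqref{LED}, we get
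\begin{align*}
S_N\ls E(0)+\int_0^{\tau_N}t^{P-1}E\,du
&\ls2^{N\delta}\DD_p+\int_0^{\tau_N}t^{P-1}I\,du\\
&\ls2^{N\delta}(\DD_p+\AA)+\eta S_N .
\end{align*}
For small $\eta$ it follows that $E(\tau_N)\ls2^{-Np}(\DD_p+\AA)$. Intermediate times are covered by \eqref{EB}.

At the endpoint, choose $R'$ and $\eta$ so that the case just proved also applies with the exponent $3+\kappa$. Together with \eqref{LED} and $2\delta<\kappa$, it gives $\int_0^\infty t^{2+2\delta}I\,du\ls\DD_p+\AA$. This bounds the additional term in Proposition~\ref{far}, and the same argument applies.
\end{proof}

If \eqref{ILED} holds, then so does \eqref{LED}, with $\AA\ls E(0)$. Indeed, the term $\eta E(\tau)$ suffices when $1+\tau\ge C_{R'}/\eta$, and for smaller $\tau$ we use \eqref{EB}. This proves Theorem~\ref{thm1}.

\section{Pointwise estimates}\label{pw}

At this level of regularity, the natural estimates for $\phi$ are pointwise in $(\tau,r)$ and in $L^2$ on the spheres.

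\begin{corollary}\label{corpw}
Under the hypotheses of Theorem~\ref{thm3} with $p>2$, we have for $r\ge R$
\[
\|r^{1/2}\phi\|^2\ls(1+\tau)^{-p}(\DD_p+\AA),\qquad \|r\phi\|^2\ls(1+\tau)^{1-p}(\DD_p+\AA),
\]
and $r\phi$ converges in $L^2(S^2)$ as $r\to\infty$.
\end{corollary}

\begin{proof}
Sobolev's inequality on unit intervals in $s$ gives $r\|\phi\|^2\ls E$. This proves the first estimate, and the second for $r\le\tau+2R_1$. In the proof of Theorem~\ref{thm3}, the right hand side of \eqref{farest} was bounded by $C\tau^\delta(\DD_p+\AA)$. Using this at time $\max(1,\tau)$, the bound on $Q_0$ becomes
\[
\int\Big(1+\frac r{1+\tau}\Big)^{q_0-1}\|D\Psi_0\|^2ds\,\Big|_{u=\tau}\ls(1+\tau)^{1-p}(\DD_p+\AA).
\]
Since $q_0>1$, we may integrate $D\psi$ outwards from $r=\tau+2R_1$ and apply Cauchy--Schwarz.
\end{proof}

For $\kappa=1$ and $p=5$, this is the rate $\tau^{-2}$ of Price's law for the radiation field. In spherical symmetry, applying the corollary to two angular derivatives of $\phi$ gives the same rates in $L^\infty$.

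\section{Trapping and the Kerr case}\label{kerr}

With trapped null geodesics, \eqref{ILED} can only hold with a loss of derivatives~\cite{Sb}. Theorem~\ref{thm3} accommodates such a loss with no further work near infinity, and without $T$ being Killing.

\begin{corollary}\label{corloss}
Assume \eqref{AF} and \eqref{EB}, and suppose that \eqref{ILED} holds with $E(\tau)$ replaced by $\sum_{j=0}^mE[T^j\phi](\tau)$, where $m\ge1$. Let $1\le p\le3+2\kappa$, and let $n\ge pm$ be an integer. Then
\[
E(\tau)\ls(1+\tau)^{-p}\Big(\DD_p+\sup_{u\ge0}E[T^n\phi](u)\Big).
\]
\end{corollary}

\begin{proof}
The energy is the square of a fixed Hilbert norm of $(\phi,T\phi)(\tau,\cdot)$. The interpolation inequality for derivatives on $[\tau,\tau+\sigma]$ and \eqref{EB} give, for $j\le m$ and $0<\sigma\le1$,
\[
E[T^j\phi](\tau)\ls\sigma^{-2m}E(\tau)+\sigma^{2(n-m)}\sup E[T^n\phi].
\]
Choose $\sigma^{-2m}=\max(1,c(1+\tau))$ with $c$ small. Then \eqref{LED} holds with $\AA\ls E(0)+\sup E[T^n\phi]$.
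\end{proof}

For $m=1$ and $p=2$ this gives the black hole estimate of~\cite{DR}, with no weights on the higher-order terms.

We turn to Kerr with $|a|<M$, where $T$ is the stationary Killing field. The null hypersurfaces which meet the smooth null infinity of Kerr in a $T$-invariant family of cuts define Bondi coordinates for large $r$. In these, $h$ is smooth in $(1/r,\theta^A)$ and vanishes at $1/r=0$; see~\cite{Sa,BV}. Thus \eqref{AF} holds with $\kappa=1$. We take $R$ large, and complete the cones by $T$-invariant spacelike leaves which end on the future event horizon.

In the rest of this section $r$ denotes the Boyer--Lindquist radius, $\Delta=r^2-2Mr+a^2$, and $r_+$ is the larger root of $\Delta$. We use the theorem of Dafermos, Rodnianski and Shlapentokh-Rothman~\cite[Theorem~3.1]{DRS}. It states that there is a compact interval $\JJ\subset(r_+,\infty)$ such that all solutions of finite energy satisfy \eqref{EB} and
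\begin{equation}\label{DRS}\tag{ILED1-Kerr}
\int_\tau^\infty\!\!\int_{\Sigma_u\cap\{r\le R'\}}\big(\phi^2+1_{r\notin\JJ}|\pa\phi|^2\big)\,du\le C_{R'}E(\tau).
\end{equation}
These estimates hold for hyperboloidal foliations (see also~\cite[Theorem~A]{AAGK}). They pass to our leaves because each of these lies between two hyperboloidal leaves a bounded time apart, and $T$ is timelike and Killing for large $r$.

We shall remove the degeneracy on $\JJ$ at a logarithmic cost. Logarithmic losses at hyperbolic trapping are well known; see~\cite{MMTT,Toh,WZ,Dya}. We prove the particular form that we need, by a one-dimensional analysis in the spirit of~\cite{MMTT}.

\begin{proposition}\label{logiled}
For all $L\ge1$ and $\tau\ge0$,
\begin{equation}\label{ILED2}\tag{ILED2-Kerr}
\int_\tau^\infty I_{R'}[\phi]\,du\le C_{R'}\big(L\,E[\phi](\tau)+e^{-2L}E[T\phi](\tau)\big).
\end{equation}
\end{proposition}

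Fix a compact interval $\JJ'\subset(r_+,\infty)$ containing $\JJ$ in its interior. We may assume that it lies in the spacelike part of the leaves. Let $v$ be smooth on $\{r\in\JJ'\}$ and compactly supported in time. Carter's separation consists in taking the Fourier transform in time and azimuth, with frequencies $\omega$ and $m$, and expanding in eigenfunctions of
\[
-\frac1{\sin\theta}\pa_\theta\sin\theta\,\pa_\theta+\Big(a\omega\sin\theta-\frac m{\sin\theta}\Big)^2,
\]
with eigenvalues $\Lambda\ge0$. Let $dx=dr/\Delta$ and ${}'=d/dx$. The coefficients $y$ of $v$, and $f$ of $\Delta(r^2+a^2\cos^2\theta)\Box_gv$, satisfy
\begin{equation}\label{ode}
y''+\Big(\big((r^2+a^2)\omega-am\big)^2-\Delta\Lambda\Big)y=f .
\end{equation}
Put $\lambda^2=\omega^2+\Lambda$ and $e[y]=|y'|^2+\lambda^2|y|^2$. From the quadratic form of the angular operator we see that $|m|\ls\lambda$. We also see that $e[y]$, summed over all frequencies, is comparable to the integral of $|\pa v|^2$ at fixed $r$.

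\begin{lemma}\label{odelem}
With $l=\log(2+|\omega|)$, solutions of \eqref{ode} satisfy
\[
\int_\JJ e[y]\ls l\int_{\JJ'\setminus\JJ}e[y]+\int_{\JJ'}\big(l^2|f|^2+|y|^2\big).
\]
\end{lemma}

\begin{proof}
For bounded $\lambda$ this is the interior elliptic estimate, so let $\lambda$ be large. Write \eqref{ode} as $y''+\lambda^2\VV y=f$. The potential $\VV$ depends on $(\omega/\lambda,m/\lambda,\Lambda/\lambda^2)$, which ranges over a compact set. It thus suffices to argue in a neighbourhood of each parameter value.

We first locate the zeros of $\VV$ in $(r_+,\infty)$. If $\omega=0$, then $\VV'<0$. Otherwise $\VV$ is a quartic in $r$ with positive leading coefficient, no cubic term, and $\VV(r_+)\ge0$. If three roots, counted with multiplicity, exceeded $r_+$, then the fourth would be negative and we would have $\VV(r_+)<0$. So there are at most two. Consequently, either
\begin{enumerate}[(a)]
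\item there is $x_0$ such that $(x-x_0)\VV'>0$ at every zero of $\VV$, or
\item $\VV$ is positive except at one point, where $\VV=\VV'=0<\VV''$; moreover $\omega\ne0$.
\end{enumerate}
Let $\tilde y$ be the product of $y$ with a cutoff which equals $1$ on $\JJ$ and is supported in the interior of $\JJ'$. In case (b), take the cutoff constant near the double zero. Let $\tilde f=\tilde y''+\lambda^2\VV\tilde y$. For real functions $z$ and $b$, integration by parts gives
\begin{equation}\label{virial}
\int(z'+b)|\tilde y'|^2+\Big(\lambda^2\big((z\VV)'-b\VV\big)-\frac{b''}2\Big)|\tilde y|^2=-\operatorname{Re}\int\tilde f\;\overline{(2z\tilde y'+b\tilde y)} .
\end{equation}

In case (a), take $z=\sinh C(x-x_0)$. For $C$ large, $(z\VV)'>0$ on $\JJ'\cap\{\VV\ge0\}$. Then choose $b\ge0$, supported in $\{\VV<0\}$, with $(z\VV)'-b\VV>0$ on $\JJ'$. This inequality persists for nearby parameters. Hence $\int e[\tilde y]\ls\int|\tilde f|^2$ for large $\lambda$, which suffices.

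In case (b), nearby parameters have $\log\lambda\ls l$, and $\VV$ has a non-degenerate minimum, which we translate to $x=0$. Set
\[
d^2=|\VV(0)|+\lambda^{-1},\qquad Y=l\int_{\JJ'}|f|^2+\int_{\JJ'\setminus\JJ}e[y].
\]
Here $d$ is small, and for a fixed large $C_1$ we have $\VV\simeq x^2$ on $\JJ'\cap\{|x|\ge C_1d\}$. In that region consider the WKB energy
\[
\mathcal E=\VV^{-1}|(\VV^{1/4}\tilde y)'|^2+\lambda^2|\VV^{1/4}\tilde y|^2\simeq|x|^{-1}|\tilde y'|^2+\lambda^2|x||\tilde y|^2 .
\]
The equation gives $|(\mathcal E^{1/2})'|\ls|x|^{-1/2}|\tilde f|+\lambda^{-1}|x|^{-3}\mathcal E^{1/2}$. We integrate inwards from the ends of $\JJ'$. Since $\lambda d^2\ge1$ and the cutoff terms are supported away from $x=0$, Gronwall's inequality and Cauchy--Schwarz give $\mathcal E\ls Y$. Therefore
\[
\int_{|x|\ge C_1d}e[\tilde y]\ls Y\log(1/d)\ls l\,Y .
\]
Next cut $\tilde y$ off at scale $d$, obtaining $\hat y$ which equals $\tilde y$ for $|x|\le C_1d$ and vanishes for $|x|\ge2C_1d$. The bound on $\mathcal E$ shows that $\hat f=\hat y''+\lambda^2\VV\hat y$ satisfies $\int|\hat f|^2\ls Y$. Apply \eqref{virial} to $\hat y$ with $(z,b)=(x,1)$. As $x\VV'\simeq x^2$ near $0$,
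\[
\int|\hat y'|^2+\lambda^2x^2|\hat y|^2\ls\int|\hat f|\,\big(d|\hat y'|+|\hat y|\big).
\]
The same right hand side bounds $\lambda\int|\hat y|^2$, by the uncertainty principle. It also bounds $\lambda^2|\VV(0)|\int|\hat y|^2$, by \eqref{virial} with $(z,b)=(0,1)$. Hence it bounds $\int|\hat y'|^2+\lambda^2d^2|\hat y|^2$. Using $1\le\lambda d^2$ and Cauchy--Schwarz, we conclude that $\int d^{-2}|\hat y'|^2+\lambda^2|\hat y|^2\ls\int|\hat f|^2\ls Y$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{logiled}]
Let $\tau'>\tau+L$. Let $v$ be the product of $\phi$ with a time cutoff which equals $1$ on $[\tau+L,\tau']$, is supported in $[\tau,\tau'+L]$, and has derivatives of size $O(L^{-1})$. Write $E=E[\phi](\tau)$ and $E'=E+E[T\phi](\tau)$. By \eqref{EB} and \eqref{DRS}, we have the spacetime bounds
\begin{align*}
\iint_{\JJ'}|\Box_gv|^2&\ls L^{-1}E,&\iint_{\JJ'}v^2+\iint_{\JJ'\setminus\JJ}|\pa v|^2&\ls E,\\
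\iint_{\JJ'}|T\Box_gv|^2&\ls E',&\iint_{\JJ'\setminus\JJ}|\pa Tv|^2&\ls E'.
\end{align*}
Now $l\ls L+e^{-2L}\omega^2$ and $l^2\ls L^2+e^{-2L}\omega^2$. Summing Lemma~\ref{odelem} over all frequencies gives $\iint_\JJ|\pa v|^2\ls LE+e^{-2L}E'$. The interval $[\tau,\tau+L]$ contributes $O(LE)$ by \eqref{EB}. Let $\tau'\to\infty$ and add \eqref{DRS}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
Let $\mathcal L_p$ denote the supremum in \eqref{mainK}. For $L\ge1$ put $\sigma=e^{-L}$, and split $\phi$ into the two solutions
\[
\phi^\flat=\frac1\sigma\int_0^\sigma\phi_{\sigma'}\,d\sigma',\qquad\phi^\sharp=\phi-\phi^\flat .
\]
Since $T\phi^\flat=(\phi_\sigma-\phi)/\sigma$, \eqref{EB} gives
\[
E[\phi^\flat](\tau)+e^{-2L}E[T\phi^\flat](\tau)\ls E[\phi](\tau),\qquad \sup_uE[\phi^\sharp](u)\ls L^{-p}\mathcal L_p .
\]
Apply \eqref{ILED2} to $\phi^\flat$. For $\phi^\sharp$, use this energy bound on $\JJ$ and \eqref{DRS} elsewhere. We obtain
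\[
\int_\tau^{2\tau+1}I_{R'}[\phi]\,du\ls L\,E[\phi](\tau)+(1+\tau)L^{-p}\mathcal L_p .
\]
With $L=\max(1,c(1+\tau))$ and $c$ small, this is \eqref{LED} with $\AA\ls E(0)+\mathcal L_p$. Theorem~\ref{thm3} now gives \eqref{mainK}. The final assertion follows from $E[\phi_\sigma-\phi](0)\ls\min\big(E[\phi](0),\sigma^2E[T\phi](0)\big)$.
\end{proof}

\section{Sharpness: the range of $p$ and the logarithm}\label{sharp}

\subsection*{The upper endpoint}

Given $\kappa>0$, consider on $\mathbb R^{1+3}$ the static metric
\[
g=-V\,du^2-2\,du\,dr+r^2\mathring\gamma,\qquad V=1-\epsilon\chi(r)r^{-\kappa},
\]
with $\epsilon>0$ small and $R=2$. It satisfies \eqref{AF}. Conservation of energy gives \eqref{EB}, and the Morawetz estimate for small perturbations of Minkowski space gives \eqref{ILED}; see e.g.~\cite{MS}.

Take spherically symmetric data which vanish for $r\le R$, with $\psi(0,\cdot)\in C_c^\infty(R,\infty)$ and $\int\psi(0,r)\,dr\ne0$. The solution vanishes on the part $r\le R$ of the cone $u=0$. By Corollary~\ref{corpw}, and by $|\psi|^2\ls E$ for $r\le R$, we have $|\psi|\ls(1+u)^{-1-\kappa}$. Moreover $\psi(u,r)$ has a limit $\psi_\infty(u)$ as $r\to\infty$.

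The wave equation reads $2\pa_u\pa_r\psi=\pa_r(V\pa_r\psi)-r^{-1}(\pa_rV)\psi$. Along an ingoing null ray, $dr/du=-V/2$, it implies
\[
\frac d{du}\int_0^{r(u)}r\,\pa_r\psi\,dr=-\frac12V\psi,\qquad \frac d{du}(V\pa_r\psi)=-\frac{V\pa_rV}{2r}\psi .
\]
Integrate the first identity from $(0,r_0)$ to the centre and let $r_0\to\infty$. Dominated convergence gives
\[
\int_0^\infty\psi_\infty\,du=-2\int\psi(0,r)\,dr\ne0 .
\]
Now integrate the second along the ray from $(0,r_0)$ to $(\tau,r)$, where $\tau\le r\le2\tau$, so that $r_0\simeq\tau$. Again by dominated convergence,
\[
r_0^{2+\kappa}\,\pa_r\psi(\tau,r)\to-\frac{\epsilon\kappa}2\int_0^\infty\psi_\infty\,du\qquad(\tau\to\infty),
\]
uniformly in such $r$. Hence $E(\tau)\gtrsim\tau^{-3-2\kappa}$ for large $\tau$.

On Kerr, Hintz~\cite[Theorem~1.2]{Hin} showed that generic smooth, compactly supported data give $|\phi|\simeq\tau^{-3}$ in the region $r\simeq\tau$. So $E(\tau)\gtrsim\tau^{-5}$ for these data.

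\subsection*{The lower endpoint and the weight}

On Minkowski space, consider a null line which meets $\Sigma_0$ at a large radius $r_0$, at an angle $\theta\le\pi/2$ to the outward radial direction. Along it, $u$ increases to $r_0(1-\cos\theta)$, so it meets $\Sigma_\tau$ for all smaller $\tau$. Take Gaussian beams along this line~\cite{Sb}, with frequency tending to infinity. In the limit, their fluxes through $\Sigma_0$ and through such a $\Sigma_\tau$ agree. The radial derivative carries the fraction
\[
\frac{(1-\cos\theta)^2}{(1-\cos\theta)^2+\sin^2\theta}=\frac{1-\cos\theta}2
\]
of the initial flux. We thus obtain solutions with $E(\tau)\simeq E(0)=1$ at some $\tau\simeq r_0\theta^2$, and with $\DD_p\ls1+r_0^p\theta^2$.

For $p<1$, the choice $\theta=r_0^{-p/2}$ shows that $\DD_p$ controls no uniform rate of decay at all. For $p\ge1$, the choice $\theta=\pi/2$ shows that $\DD_p$ controls no rate better than $\tau^{-p}$.

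\subsection*{The logarithm}

On Schwarzschild, let $t$ be the static time, and let $x$ be the tortoise coordinate vanishing at $r=3M$. Take $\tau=t$ near $x=0$. For a spherical harmonic of degree $\ell$, with $\omega^2=\ell(\ell+1)/27M^2$, the equation near $x=0$ is
\[
\pa_t^2\psi-\pa_x^2\psi+\Big(\omega^2\big(1-c_0x^2+O(|x|^3)\big)+O(1)\Big)\psi=0,\qquad c_0>0 .
\]
Let $f(t,y)$ solve $2i\pa_tf+\pa_y^2f+c_0y^2f=0$ with Gaussian data. Its $L^2$ norm is constant, and its Schwartz seminorms grow at most exponentially. The function $\omega^{-3/4}e^{-i\omega t}f(t,\omega^{1/2}x)$, cut off to a fixed neighbourhood of $x=0$, solves the wave equation up to an error $O(\omega^{-1/2}e^{Ct})$ in $L^2(dx)$.

By the energy inequality, the exact solution with the same data has $E(c\log\omega)\gtrsim1$ for some small $c>0$. Its data satisfy $\DD_p\simeq1$ and $E[T\phi](0)\ls\omega^2$, so $E[\phi_\sigma-\phi](0)\ls\min(1,\sigma^2\omega^2)$. Letting $\ell\to\infty$, we see that $|\log\sigma|^p$ in \eqref{mainK} cannot be replaced by $o(|\log\sigma|^p)$. This is the familiar Ehrenfest time obstruction; compare~\cite{BBR}.

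\section{Discussion}

The rays of Section~\ref{sharp} also give a heuristic explanation of the hierarchy. On a ray at angle $\theta$, the symbol of $D(D+\N)^{-1}$ has squared modulus $(1-\cos\theta)/2$. The flux $\int r^p(\pa_r\psi)^2dr$ weights the energy of the ray by $r^p(1-\cos\theta)$, and this grows along the ray at large $r$ when $p>2$. The flux at level $k$ weights it instead by $r^p(1-\cos\theta)^{k+1}$. For $p=k+1$, this is the $p$-th power of the retarded time which the ray still needs in order to reach null infinity. The fluxes of the extended hierarchy are therefore the moments of the escape time.

The exponent $3+2\kappa$ has a different origin. The outgoing wave is scattered back by the $r^{-\kappa}$ part of the metric, and the scattered wave has $\pa_r\psi$ of size $r^{-2-\kappa}$. The exponent is sharp in the class \eqref{AF}. Special metrics, or special angular modes, may decay faster, and we do not address this here. Nor do we obtain leading-order asymptotics, for which we refer to~\cite{Hin,AAGK,LO} in the smooth setting.

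\end{document}
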